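# Deterministic Integer Sorting in o(n log log n) Time with No Extra Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sort $n$ integers on a word RAM deterministically in $o(n\log\log n)$ time, for every word length $w$. This improves Han's $O(n\log\log n)$ bound from 2002. For $w\ge\log^{2+\varepsilon}n$ we sort deterministically in $O(n)$ time, which removes the randomness from the signature-sort theorem of Andersson, Hagerup, Nilsson and Raman. Both bounds hold with $O(1)$ words of extra memory. The main tool is a deterministic method, based on multiplicity codes, for finding the prefixes that many keys share.

## 1. Introduction

We use the standard word RAM with word length $w\ge\log n$. It has addition, subtraction, multiplication, comparisons, shifts and bitwise operations. As with fusion trees, $O(1)$ constants depending only on $w$ are available. Each key is one word.

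**Previous results.** The best deterministic bound for general $w$ is $O(n\log\log n)$. Andersson, Hagerup, Nilsson and Raman [3] obtained it with large space, and Han [9] with linear space. The best randomized bound is $O(n\sqrt{\log\log n})$, due to Han and Thorup [10].

Linear *expected* time is known for $w\ge\log^{2+\varepsilon}n$ [3], and even for $w=\Omega(\log^2n\log\log n)$ [5]; see [13] for a recent account. To our knowledge, deterministic linear time was known only for $w=O(\log n)$, by radix sort, and for $w=n^{\Omega(1)}$, by fusion trees [8, 14].

Franceschini, Muthukrishnan and Pătraşcu [7] showed that RAM sorting needs only $O(1)$ extra words. Their transformation is deterministic for polylogarithmic $w$ and randomized for larger $w$.

**New results.** All our algorithms are deterministic, and all bounds are worst-case. We write $\log^{(i)}$ for the $i$-fold logarithm.

**Theorem 1.** For every $w\ge\log n$, one can sort $n$ keys in linear space and time
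$$O\!\left(n\log\log n\cdot\frac{\log^{(4)}n}{\log^{(3)}n}\right)=o(n\log\log n).$$

**Theorem 2.** If $\lambda=w/\log^2n$ is at least $\log^2w$, one can sort $n$ keys in linear space and time $O(n\log w/\log\lambda)$. In particular, the time is $O(n)$ when $w\ge\log^{2+\varepsilon}n$ for a fixed $\varepsilon>0$.

**Theorem 3.** For any $w$, suppose a deterministic algorithm sorts any $N\le n$ keys in time $\tau N$ and $O(N)$ words, where $\tau\ge1$. Then $n$ keys can be sorted deterministically in time $O(\tau n)$ with $O(1)$ extra words. Hence Theorems 1 and 2 hold in place.

Thorup [16] gave a deterministic reduction that turns sorting in time $\tau$ per key into a priority queue with $O(\tau)$ time per operation. We therefore also obtain deterministic priority queues with $o(\log\log n)$ time per operation, and with constant time when $w\ge\log^{2+\varepsilon}n$.

We do not improve the randomized bounds, and linear-time sorting for all $w$ remains open. As in the transformation of [7], Theorem 3 modifies keys temporarily.

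**Approach.** Signature sort hashes pieces of the keys with a random function. Deterministically, we can afford to construct an injective hash function for a *small* set of strings. So it is enough to find the few prefixes that many keys share. No fixed sample finds them, and no fixed hash function separates them.

We let the hash function vary with a key's position in the array. A prefix with many copies is then hashed by many functions, and it has too few bits to collide under all of them. Consequently, sorting the hash values brings its copies together (Section 3). Sorting separately for each prefix length gives Theorem 2.

For Theorem 1 we must test several prefix lengths with one sort. The hash values of longer prefixes then scatter the copies of a shorter prefix. We handle this by treating those hash values as further digits of the position (Section 5.3). The resulting step shrinks either the keys or the sets by a large factor, a dichotomy like that of Beame and Fich [4].

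## 2. Preliminaries

Logarithms are base 2, and $[K]=\{0,\dots,K-1\}$. We assume that $n$, and hence $w$, exceeds a large constant. Operations on $O(w)$-bit numbers take constant time.

Until Section 7, we append to each key its index and pad it to $\omega$ bits, where $\omega\in[2w,4w)$ is a power of two. The keys are then distinct.

We use three known deterministic results.

- **Splitting** [10]. A set of $m$ distinct keys can be partitioned in $O(m)$ time and space into sets $X_1<X_2<\cdots$, each of size at most $\sqrt m$.
- **Fusion nodes** [8, 14]. Up to $w^{1/4}$ keys held in an array can be indexed with $O(1)$ additional words, supporting insertion, rank and select in constant time. Sets of $w^{O(1)}$ keys can be sorted in linear time and space. The most significant set bit of a word can be found in constant time.
- **Packed sorting** [2]. Given $N$ records of $u\ge\log w$ bits, packed $\Theta(w/u)$ to a word, mergesort with word-parallel bitonic merging sorts them in time $O((1+Nu/w)\log N\log w)$.

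## 3. Sorting by signatures clusters equal values

For a polynomial $f$ over a prime field $\mathbb F_q$, its *jet* of order $s$ at $y$ is
$$J_yf=(f(y),f'(y),\dots,f^{(s-1)}(y)).$$

The next lemma is a form of the argument of Kalev and Ta-Shma [11], which builds on Kopparty [12].

**Lemma 4.** Let $h,P\le q$, and let $T\subseteq\mathbb F_q\times\mathbb F_q^s$ satisfy $|T|<h^s$. There are lists $C(t)$ for $t\in T$, each with at most $sh$ polynomials, with the following property. Every $f$ of degree less than $P$ has a set $E(f)$ of at most $shP$ points such that
$$t=(y,J_yf)\in T\ \text{ and }\ y\notin E(f)\quad\Longrightarrow\quad f\in C(t).$$
The lists can be computed in time polynomial in $|T|,s,h,P$ and $\log q$.

*Proof.* Take $|T|+1$ monomials in $Y_0,\dots,Y_{s-1}$ with all exponents below $h$. By linear algebra, some nonzero combination $Q_0$ of them vanishes at $v$ for every $(y,v)\in T$.

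While $Q_i$ is nonconstant, put $Q_{i+1}=\partial Q_i/\partial Y_j$, where $Y_j$ is the highest-indexed variable in $Q_i$. This derivative is nonzero because $h\le q$. After at most $sh$ steps we reach a nonzero constant. Write $Q[f]=Q(f,f',\dots,f^{(s-1)})\in\mathbb F_q[X]$.

*Claim.* If $Q_{i+1}(v)\ne0$, then at most one $f$ of degree less than $P$ satisfies $J_yf=v$ and $Q_i[f]=0$.

Write $f=\sum_e\phi_e(X-y)^e$. The jet determines $\phi_e$ for $e<s$. For $s\le e<P$, the coefficient of $(X-y)^{e-j}$ in $Q_i[f]$ is
$$Q_{i+1}(v)\,\frac{e!}{(e-j)!}\,\phi_e+(\text{a function of }\phi_0,\dots,\phi_{e-1}).$$
The multiplier of $\phi_e$ is nonzero because $e<q$. The coefficients are therefore determined one by one, which proves the claim and computes the only candidate.

Let $C(y,v)$ contain this candidate for each $i$ with $Q_{i+1}(v)\ne0$. Given $f$, take the least $i$ with $Q_i[f]\ne0$, and let $E(f)$ be the set of roots of $Q_i[f]$. This polynomial has degree at most $shP$.

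Suppose $(y,J_yf)\in T$ and $y\notin E(f)$. Then $Q_i(J_yf)\ne0$, so $i\ge1$. Since $Q_{i-1}[f]=0$, the claim gives $f\in C(y,J_yf)$. ∎

Now consider $m$ items, each with a *value* $f$ and a *history* $a_1\cdots a_\nu\in[K]^\nu$. Values and histories may be related arbitrarily. For each $u\in\{1,\dots,\nu\}$, fix:

- an integer $\pi(u)$ with $0\le\pi(u)<u$, and a prime $q_u\ge\max(h,P)$;
- an injective encoding of values as polynomials of degree less than $P$ over $\mathbb F_{q_u}$;
- an injective encoding of the block $a_{\pi(u)+1}\cdots a_u$ as a point $y_u\in\mathbb F_{q_u}$.

An item's *$u$-th jet* is $J_{y_u}f$. Assume that iterating $\pi$ takes every $u$ to $0$ within $\gamma$ steps.

Each item also has a *signature*, a string of fixed length. We require:

> $(*)$ For each $u$ there is a length $L_u$ such that the first $L_u$ symbols of the signature are determined by $f$ and $a_1\cdots a_u$, and these symbols determine $a_1\cdots a_u$ and the first $u$ jets.

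Sort the items lexicographically by signature. Cut the sorted list into *chunks* of $B$ items; the last may be shorter.

A value is *heavy* if at least $B$ items have it. The *group* $[f,a]$ consists of the items with value $f$ whose history begins with $a$. The group is *complete* if $|a|=\nu$.

**Lemma 5 (clustering).** Suppose $h^s\ge m$, and put $D=shP$. The items with heavy values can be partitioned into at most $4K\nu\gamma D^\gamma m/B$ groups, each of which is complete or lies within one chunk.

*Proof.* There are at most $m/B$ heavy values. Call a group *split* if it meets two chunks. Fix $u\ge1$. We count the split groups $[f,a]$ with $f$ heavy and $|a|=u$.

For each chunk except the last, take the first $L_u$ symbols of its last signature. This gives a set $S$ of fewer than $m/B$ strings. By $(*)$, the signatures in $[f,a]$ share their first $L_u$ symbols, and so do all signatures between them. If the group is split, this common prefix therefore lies in $S$.

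Let $j$ range over the nonzero numbers among $u,\pi(u),\pi^2(u),\dots$. There are at most $\gamma$ of them. Each string in $S$ determines a $j$-th point and a $j$-th jet. Apply Lemma 4 to the set of these pairs, obtaining lists $C_j$ and sets $E_j(f)$. Every split group falls into one of two cases.

1. *For every $j$, its point $y_j$ lies in $E_j(f)$.* These points determine $a$, because their blocks partition $\{1,\dots,u\}$. Each $f$ has at most $D^\gamma$ such groups.
2. *For some $j$, the value $f$ lies in the list $C_j$ belonging to the group's string in $S$.* That string determines $a$. Each string accounts for at most $\gamma sh$ such groups.

Summing over $u$, and including $u=0$, the number of split groups with heavy values is at most
$$\frac mB\bigl(1+\nu(D^\gamma+\gamma sh)\bigr)\le3\nu\gamma D^\gamma\frac mB.$$

Start from the groups with empty $a$. Repeatedly replace a split, incomplete group by its at most $K$ one-symbol extensions. The final partition has at most $m/B+3K\nu\gamma D^\gamma m/B$ groups. ∎

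## 4. Parameters and word-level computation

### 4.1 Phases

The algorithms run in *phases*. A phase receives sets of total size $O(n)$, each with at most $2^M$ keys, where $M\le\log n$. It reduces sorting them to sorting sets of at most $B$ keys.

A phase has a parameter $k$, a power of two exceeding a large constant, which satisfies one of two conditions:
$$\textbf{(P)}\quad k^{16}M^2\log w\le w,\qquad\qquad\textbf{(R)}\quad k^{16}M\le\log n.$$
Put
$$K=2^{\lceil\max(M/k,\;c_0\log w)\rceil},\qquad B=K^{c_2},\qquad b=B/K^8.$$
The constant $c_0$ is large enough that every factor $w^{O(1)}$ arising within a phase is at most $K$. The constant $c_2\ge20$ is fixed in Lemma 8. We assume $B<2^M$.

Let $\kappa$ be least with $bK^\kappa\ge2^M$, so that $9\le\kappa\le k$. Let $q$ be a prime in $(2K^\kappa,4K^\kappa]$. Then $q\le2^M/K$. Every prime we use is at most $n/w$, so one sieve supplies them all in $O(n)$ time.

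While processing a set of size $m>B$, we will need *short sorts*. These sort equal-length records of total length $O(mk^{16}M)$ bits.

- Under (P), we allow $O(km)$ records. Packed sorting takes $O(m)$ time.
- Under (R), we allow $O(m)$ records of $O(\log n)$ bits. As in [10], we process all sets in lockstep, tag each record with its set, and radix sort all records together in base about $\sqrt n$. This costs $O(m)$ per set, plus $O(\sqrt n)$ per global sort.

There will be only polylogarithmically many global sorts. So in both cases we may charge $O(m)$ for a short sort.

### 4.2 Running a program on many inputs

We need two standard operations on $g$ fields of width $v$ in an otherwise zero number.

To *gather* them from stride $u\ge gv$ to stride $v$, multiply by $\sum_{j<g}2^{(g-1-j)(u-v)}$. Up to a common shift, copy $j$ of field $i$ lands at offset $(i-j)u+jv$. The copies are disjoint, and a mask keeps those with $i=j$.

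To *spread* them from stride $v$ to stride $u\ge(g+1)v$, multiply by $\sum_{j<g}2^{j(u-v)}$ and mask.

**Lemma 6.** Consider a straight-line program with $O(g)$ instructions and $O(1)$ inputs and outputs. It operates on nonnegative $\beta$-bit integers using $+$, $-$, $\times$, fixed masks and fixed shifts. If $g^2\beta=O(w)$, it can be run on $N$ inputs in time $O(N)+w^{O(1)}$. The program may also use fixed tables with $a$-bit addresses, $a\le\beta$, provided their $g$-fold product tables of size $2^{ga}$ have been precomputed.

*Proof.* Double $\beta$, and run $g$ inputs at once, storing the $g$ values of each variable at stride $\beta$. Additions, subtractions, masks and masked shifts act on all $g$ values simultaneously.

For a multiplication, spread one operand to stride $2g\beta$ and multiply. The product of values $i$ and $j$ appears at offset $(i+2gj)\beta$. Keep the products with $i=j$ and gather them.

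For a lookup, spread the addresses, gather them to stride $a$, and consult the product table. Each instruction thus costs $O(1)$ for $g$ inputs. ∎

Such a program can reduce modulo a fixed prime in $O(1)$ instructions, using a precomputed reciprocal.

### 4.3 Jets of all prefixes

In this subsection and in Section 5, strings have length $\ell$, a power of two with $k^{16}M<\ell\le2\omega$. They are cut into $r\le k$ equal *pieces*, where $r$ is a power of two. A *prefix* of such a string always consists of whole pieces.

**Lemma 7.** For each $t\le r$ there is an injective encoding of $t$-piece prefixes as polynomials of degree less than $\omega$ over $\mathbb F_q$, with the following property. Given $O(k)$ points, an order $s=O(k)$ and $N$ strings, we can compute the jets of all their prefixes at all the points in time $O(N)+w^{O(1)}$. The output for each string occupies $O(k^3M)$ bits, in any fixed layout, which may include fixed labels.

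*Proof.* Put $\delta=\lfloor\log q\rfloor$, $\beta=4\delta$ and $P_0=\lceil\ell/(r\beta)\rceil$. Cut each piece into $\delta$-bit digits, padding with zeros, and deal the digits cyclically into four *strands*.

A mask and a shift isolate a strand as the integer $\sum_{i<P_0}g_i2^{\beta(P_0-1-i)}$. Associate with it the polynomial $g(X)=\sum_i g_iX^i$. Encode a prefix by concatenating the coefficient lists of its strands.

Let $G=\prod_y(X-y)^s$, with $y$ ranging over the given points, and let $e=\deg G=O(k^2)$. The required jets are linear functions of the residues $g\bmod G$ of the strands.

Let $\alpha_i\in[q]$ be the coefficient of $X^{e-1}$ in $X^i\bmod G$. Multiply a strand by $\sum_{i<P_0+e-1}\alpha_i2^{\beta i}$. No carry crosses a $\beta$-bit slot, because $\omega2^\delta q<2^\beta$. For $0\le j<e$, slot $P_0-1+j$ holds
$$z_j=\sum_ig_i\alpha_{i+j}.$$
Modulo $q$, this is the coefficient of $X^{e-1}$ in $X^jg\bmod G$.

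The linear map from $g\bmod G$ to $(z_0,\dots,z_{e-1})\bmod q$ is invertible: a nonzero residue of degree $d$ has $z_{e-1-d}\not\equiv0$. So the jets are linear functions of the numbers $z_j$ of all the strands.

Each product has at most $4\ell/r$ bits. One multiplication therefore handles the same strand of every fourth piece, and sixteen multiplications handle the whole string. In each result, the useful fields have width $e\beta$ and stride $4\ell/r\ge re\beta$, so we can gather them.

It remains to apply a fixed linear map over $\mathbb F_q$ to $O(k^3)$ numbers and lay out the result. This is a program of $O(k^6)$ instructions on $O(k^3M)$-bit integers. Lemma 6 applies because $k^{15}M\le w$. All constants can be computed in time $w^{O(1)}$. ∎

## 5. Finding frequent prefixes

Throughout this section we have a list of $m$ strings, possibly with repetitions, where $B<m\le2^M$. A set of prefixes *misses* a string *at threshold $B$* if it omits some nonempty prefix of that string that at least $B$ of the strings share.

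### 5.1 The flat test

**Lemma 8.** Assume (P), or assume (R) and $r\le2$. In $O(m)$ time we can find at most $m/K^5$ prefixes that miss at most $m/K$ strings at threshold $B$.

*Proof.* **Algorithm.** Give string number $i\in[m]$ the history consisting of the $\kappa$ base-$K$ digits of $\lfloor i/b\rfloor$. Let $y_u$ be the integer with base-$K$ digits $1a_1\cdots a_u$. Distinct initial segments of histories then give distinct points of $\mathbb F_q$.

Put $h=K$, $P=\omega$ and $s=\kappa+c_2$, so that $h^s\ge m$. For each $t\le r$, let the value $f$ of a string be its $t$-piece prefix, and form the signature
$$a_1,\ J_{y_1}f,\ a_2,\ J_{y_2}f,\ \dots,\ a_\kappa,\ J_{y_\kappa}f.$$
This satisfies $(*)$ with $\pi\equiv0$ and $\gamma=1$.

Each run of $b$ consecutive strings uses the same points. Hence Lemma 7 produces all signatures, packed and tagged by $t$, in $O(m)$ time. One short sort orders them.

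For each $t$, cut the sorted list into chunks of $B$ and keep every $b$-th signature. For each chunk, let $T$ be the set of pairs $(y_u,J_{y_u}f)$ in its kept signatures. Then $|T|\le K^9<h^s$. Apply Lemma 4 to $T$, and output every prefix whose encoding appears in one of the lists.

**Cost.** Each chunk takes time at most $K^{c_1}$, for an absolute constant $c_1$. There are at most $2rm/B\le Km/B$ chunks. Set $c_2=c_1+20$. Then the total time spent on chunks, and hence the output size, is at most $m/K^5$.

**Missed strings.** Fix $t$. Here $D=sK\omega$ and $4\kappa s\omega\le K$. By Lemma 5, the strings with heavy values form at most $K^3m/B$ groups, each complete or within one chunk. We show that such a group $[f,a]$ has at most $K^3b$ members if $f$ was not output.

A complete group has at most $b$ members. Suppose instead that $[f,a]$ lies within one chunk. Call an extension $a'$ of $a$, including $a$ itself, *dense* if $[f,a']$ has at least $b$ members.

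For a nonempty dense $a'$, the stretch from the first to the last member of $[f,a']$ contains a kept signature. That signature agrees with the group's signatures through the $|a'|$-th jet. So the point $y$ of $a'$ satisfies $(y,J_yf)\in T$. Since $f$ was not output, $y\in E(f)$.

There are therefore at most $D+1$ dense extensions. Repeatedly expanding the dense incomplete ones partitions $[f,a]$ into at most $K(D+1)\le K^3$ groups, each with at most $b$ members.

Summing over $t$, the number of missed strings is at most
$$r\cdot\frac{K^3m}{B}\cdot K^3b=\frac{rm}{K^2}\le\frac mK.\qquad∎$$

### 5.2 Locating strings in a small trie

The next lemma uses signatures as in [3], followed by one true comparison as in the blind search of [1].

**Lemma 9.** Let $\Pi$ be a nonempty prefix-closed set of at most $m/K^3$ prefixes. In $O(m)$ time we can find, for every string, its longest prefix in $\Pi$.

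*Proof.* Pad the members of $\Pi$ to length $\ell$, obtaining a set $R$. We first choose at most $2k$ evaluation points that separate all pairs of distinct, equal-length prefixes of members of $R$.

There are fewer than $m^2\le K^{2k}$ such pairs. The two polynomials of a pair agree at fewer than $\omega$ points. So some point of $[\omega K]\subseteq\mathbb F_q$ leaves at most a $1/K$ fraction of the remaining pairs unseparated. We find it by trying every point and counting collisions with a comparison sort. After $2k$ rounds no pair remains. The total time is $|R|Kw^{O(1)}=O(m)$.

Give each input string and each member of $R$ a signature of $r$ tuples. Tuple $t$ lists the values of its $t$-piece prefix at the chosen points. Compute these signatures by Lemma 7 and short-sort them with identifiers attached. Compare each input string $x$ with the nearest member of $R$ on each side of it in this order.

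One of those two members shares as many leading pieces with $x$ as any member of $R$ does. To see this, suppose $z^*\in R$ attains the maximum $d\ge1$. The signatures of $x$ and $z^*$ share $d$ leading tuples. So the nearest $z\in R$ on the side of $z^*$ shares them too. By the choice of points, $z$ and $z^*$ have the same $d$-piece prefix.

The answer for $x$ is the longest member of $\Pi$ that is a prefix of the first $d$ pieces of $z$. We tabulate this for every pair $(z,d)$. ∎

### 5.3 The nested test

This subsection is needed only for Theorem 1. Put $A=\log\log n$. Let $\rho$ be the largest power of two at most $\sqrt A$, and put $\nu=\rho^{7\rho}$. Assume (R) together with
$$w\le\log^3n,\qquad k\ge\nu,\qquad\log K\ge(\log n)^{1/5}.\tag{1}$$

**Lemma 10.** Let $r=\rho$ and $\ell\le w/\nu^4$. Put
$$K_1=\max\bigl(K,\ 2^{\lceil(\log m)/\rho\rceil}\bigr),\qquad B_1=K_1^{20}.$$
In $O(m)$ time we can find at most $m/K^5$ prefixes that miss at most $m/K$ strings at threshold $B_1$. This uses tables computed once in $o(n)$ time.

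*Proof.* **Signatures.** Put
$$\gamma=\rho^2,\qquad h=2^{\lfloor(\log K_1)/\gamma\rfloor},\qquad s=2\rho\gamma,\qquad P=\omega.$$
Then $h^\gamma\le K_1$ and $h^s\ge K_1^\rho\ge m$.

Let $\operatorname{low}(u)$ be the largest power of two dividing $u$, and put $\pi(u)=u-\operatorname{low}(u)$. This is the dyadic decomposition of Fenwick [6].

Write $t=\operatorname{low}(u)$, and choose a prime $q_u\in(K_1^t,2K_1^t]$. Encode a block of $t$ symbols from $[K_1]$ as a point by reading it in base $K_1$. Encode a prefix as a polynomial by taking its base-$K_1^t$ digits as coefficients. A jet over $\mathbb F_{q_u}$ is written with $s(t+1)$ symbols from $[K_1]$.

For each string, define sequences $\sigma^{\rho+1},\sigma^\rho,\dots,\sigma^1$ over $[K_1]$ as follows.

- The sequence $\sigma^{\rho+1}$ consists of the $\rho$ base-$K_1$ digits of the string's index.
- Given $\sigma^{d+1}=a_1a_2\cdots$, form $\sigma^d$ by inserting $J_{y_u}f_d$ after each $a_u$. Here $f_d$ is the string's $d$-piece prefix, and $y_u$ encodes $a_{\pi(u)+1}\cdots a_u$.

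The signature is $\sigma^1$.

We have $\sum_{u\le N}\operatorname{low}(u)\le N(1+\log N)$ and $1+\log\nu\le\gamma$. So, as long as the length is at most $\nu$, one round of insertions multiplies it by at most $1+2s\gamma\le\rho^6$. By induction, all the sequences have length at most $\rho^{6\rho+1}\le\nu$.

**The same signatures satisfy $(*)$ for every $d$.** Take $f_d$ as the value and $\sigma^{d+1}$ as the history. Consider the part of $\sigma^1$ before the symbol $a_{u+1}$, or all of $\sigma^1$ if $a_u$ is the last history symbol.

This part contains $a_1,\dots,a_u$ and the first $u$ jets at fixed positions. Each of its other symbols is computed from earlier symbols and from some $f_{d'}$ with $d'<d$, and $f_d$ determines $f_{d'}$. So the whole part is determined by $f_d$ and $a_1\cdots a_u$, as required. Also, iterating $\pi$ reaches $0$ within $1+\log\nu\le\gamma$ steps.

**Computing the signatures.** A coordinate of a jet is an inner product, modulo $q_u$, of the digits of a prefix with a vector that depends on $y_u$. Split the digits into four strands as in Lemma 7. For each strand, look up the packed vector by $y_u$, multiply, and extract one slot. Then add the four results, reduce modulo $q_u$, and cut the answer into symbols.

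Including the assembly of $y_u$, this takes $O(\nu)$ instructions per coordinate. The whole signature takes $O(\nu^2)$ instructions on $O(\ell)$-bit integers, with table addresses of at most $\nu M$ bits.

Apply Lemma 6 with $g=\nu^2$, which is allowed because $\nu^4\ell\le w$. By (R) and $k\ge\nu$, each product table has at most $2^{\nu^3M}\le\sqrt n$ entries. The tables depend only on $K_1$, $\ell$ and the instruction, so there are polylogarithmically many. Building all of them takes $o(n)$ time.

**Sampling.** Short-sort the signatures with identifiers attached, and cut the list into chunks of $B_1$ strings. Apply Han–Thorup splitting to the actual strings of each chunk, breaking ties by index. Arrange the resulting parts in order and sample every $\sqrt{B_1}$-th string. Output all nonempty prefixes of the sampled strings. There are at most $\rho m/K_1^{10}\le m/K^5$ of them.

Suppose at least $3\sqrt{B_1}$ strings of a chunk share a prefix. They form an interval in the chunk's true order. At most two parts lie only partly in this interval, and each part has size at most $\sqrt{B_1}$. So the strings with this prefix fill at least $\sqrt{B_1}$ consecutive positions, and the prefix is output.

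**Missed strings.** By (1), $4\nu\gamma(s\omega)^\gamma=2^{O(A^2)}\le K_1$. Hence, for each $d$, Lemma 5 with chunk size $B_1$ gives at most $K_1^3m/B_1$ groups. Complete groups are singletons, because the history contains the index. If $f_d$ is not output, each of its groups therefore has fewer than $3\sqrt{B_1}$ members. The number of missed strings is at most
$$\frac{3\rho K_1^3m}{K_1^{10}}\le\frac mK.\qquad∎$$

## 6. The sorting algorithms

### 6.1 Tasks

A *task* $(X,p,\ell)$ is a set $X$ of distinct $\omega$-bit items that agree on their first $p$ bits. An item's *window* consists of its next $\ell$ bits. We apply the lemmas of Section 5 to the windows, with $m=|X|$.

An item is *bad* if at least $B$ items of its task have the same window. A task is *finished* if $|X|\le B$ or $\ell\le k^{16}M$. Each set enters a phase as a task with $p=0$ and $\ell=\omega$, so initially no item is bad.

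Let $\Pi$ be as in Lemma 9. We *divide $X$ along $\Pi$* as follows. Locate all windows, and delete the members of $\Pi$ that are not a prefix of any window. For each remaining $v\in\Pi$, form a set $X_v$ containing:

- the items whose longest prefix in $\Pi$ is $v$;
- for each child $u$ of $v$ in $\Pi$, one *placeholder*, which is a copy of some item whose window has prefix $u$.

No other item of $X_v$ has prefix $u$. So the placeholder compares with the other items exactly as every item with prefix $u$ would. Once all the sets $X_v$ are sorted, we obtain the order of $X$ by recursively replacing each placeholder for $u$ with the list for $X_u$. We keep the sets in linked lists and perform all replacements at the very end, in linear time. Until then, placeholders are treated as ordinary items.

Dividing takes $O(m)$ time and creates at most $m/K^3$ placeholders. Moreover,
$$|X_v|\le\text{the number of windows in }X\text{ with prefix }v.\tag{2}$$

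Each $X_v$ becomes a task in one of two ways. It may *keep* the old window. Or, if $v$ has $t$ pieces, it may *narrow* the window to piece $\min(t+1,r)$.

New placeholders are never bad. Any other item becomes bad only if all of the following hold: its window is narrowed, $t<r$, and at least $B$ items of $X$ share its $(t+1)$-piece prefix. That prefix is not in $\Pi$.

### 6.2 Two kinds of step

**Simple step with $r$ pieces.** Run the flat test, close its output under prefixes, divide along the result, and narrow every window.

This takes $O(m)$ time and divides $\ell$ by $r$. By Lemma 8, at most $m/K$ items become bad.

**Compound step.** This step requires the hypotheses of Lemma 10.

1. Run the nested test. Let $\Pi_1$ be the prefix closure of its output, and locate all windows in $\Pi_1$.
2. Define an item's *exit* as the shortest prefix of its window outside $\Pi_1$, or the whole window if there is none. Encode each exit $u$ as the $2\ell$-bit string $u10\cdots0$. Run the flat test on these strings with $r=1$.
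3. Add the prefixes it reports to $\Pi_1$, close under prefixes to obtain $\Pi$, and divide along $\Pi$.
4. If $v\in\Pi_1$, narrow the window of $X_v$. If $v\notin\Pi_1$, keep the window, but *abandon* the task if $|X_v|\ge B_1$.

**Lemma 11.** A compound step takes $O(m)$ time, and at most $3m/K$ items become bad or are abandoned. Every resulting task that is neither finished nor abandoned has window length $\ell/\rho$ or size at most $m^{40/\rho}$.

*Proof.* Lemmas 8–10 give the time bound and $|\Pi|\le m/K^3$.

An item that becomes bad lies in some $X_v$ with $v\in\Pi_1$. Its exit is outside $\Pi$ and is a prefix of at least $B$ windows. All those windows have the same exit. So the flat test missed the item, and there are at most $m/K$ such items.

If $X_v$ is abandoned, then $v\notin\Pi_1$, and by (2) at least $B_1$ windows have prefix $v$. The nested test missed all of them. The abandoned tasks therefore contain at most $m/K$ old items and at most $|\Pi|$ new placeholders.

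Every other task that keeps its window has size less than $B_1\le\max(B,m^{40/\rho})$. ∎

### 6.3 Completing a phase

An *attempt* applies steps until every task is finished or abandoned.

Under (P), we use simple steps with $r=k$. An attempt then has
$$S=O(\log w/\log k)$$
rounds.

Under (R) and (1), we first use $O(\log\nu)=O(\sqrt A\log A)$ simple steps with $r=2$ to make $\ell\le w/\nu^4$. We then use compound steps. Each compound step divides $\ell$ by $\rho$ or divides $\log m$ by at least $\rho/40$. Both quantities start at $2^{O(A)}$, so an attempt has
$$S=O(A/\log A)$$
rounds.

After the attempt, take each finished task with more than $B$ items. Its windows have at most $k^{16}M$ bits. Short-sort it by window, and cut it into consecutive sets with equal windows.

Every set that still has more than $B$ items is abandoned or consists of bad items. Suppose the attempt began with $N$ items. Since $S=O(\log w)$ and $K\ge w$, these large sets have total size $O(SN/K)\le N/2$. We start a new attempt on them, with $p=0$ and $\ell=\omega$.

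The sizes of successive attempts decrease geometrically. Thus **a phase takes $O(nS)$ time and leaves only sets of size at most $B$.**

A phase increases the number of items by a factor of at most $1+1/w$. We use $O(\log w)$ phases, so there are always $O(n)$ items. Every step uses linear workspace, so the total space is $O(n)$.

### 6.4 Proof of Theorem 2

Start with $M=\log n$. If $M\le4c_0c_2\log w$, sort the current sets with fusion trees in linear time and stop.

Otherwise, let $\lambda=w/M^2$, and let $k$ be the largest power of two at most $\lambda^{1/32}$. Since $\lambda\ge\log^2w$, condition (P) holds. Run a phase, in time $O(n\log w/\log\lambda)$. It replaces $M$ by
$$M'=\log B\le2c_2\max(M/k,\ c_0\log w)\le M/2.$$

If the second term attains the maximum, we stop at the next iteration. Otherwise the new value of $\lambda$ is at least
$$\frac{\lambda k^2}{4c_2^2}\ge\lambda^{1+1/32}.$$

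So $\log\lambda$ grows geometrically, and it never exceeds $\log w$. The costs of the phases form a geometric series dominated by its first term. ∎

### 6.5 Proof of Theorem 1

If $w\ge\log^3n$, apply Theorem 2. Otherwise, apply $t=\lceil A/\log A\rceil$ rounds of Han–Thorup splitting, in time $O(nt)$. We may then take $M=2^{-t}\log n$.

While $M>(\log n)^{1/3}$, put $\Lambda=(\log n)/M$, let $k$ be the largest power of two at most $\Lambda^{1/16}$, and run a phase.

Condition (R) holds by the choice of $k$. Condition (1) holds because
$$\log k=\Omega(A/\log A),\qquad\log\nu=O(\sqrt A\log A),\qquad M/k\ge(\log n)^{1/5}.$$
The phase takes $O(nA/\log A)$ time. It replaces $M$ by at most $2c_2M/k$, and hence replaces $\Lambda$ by at least $\Lambda^{1+1/32}$.

The quantity $\log\Lambda$ starts at $t$ and stays below $A$. There are therefore $O(\log(A/t))=O(\log\log A)$ phases.

Afterwards every set has at most $2^{w^{1/3}}$ keys, and Theorem 2 sorts each set in linear time. The total time is
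$$O\!\left(\frac{nA\log\log A}{\log A}\right)=O\!\left(n\log\log n\cdot\frac{\log^{(4)}n}{\log^{(3)}n}\right).\qquad∎$$

## 7. Removing the extra space

We return to the original $w$-bit keys and use two more known results.

- A sorted array of $N$ keys can be compressed in place to free $\Theta(N\log N)$ contiguous bits, and later restored, in $O(N)$ time [7, Lemma 1].
- Two adjacent sorted arrays can be merged in place in linear time [15].

**Proof of Theorem 3.** Let $\theta$ be the largest power of two at most $w^{1/8}$. Up to $\theta^2$ keys can be sorted in place in linear time. Build a fusion node on them, breaking ties by position, pack their ranks into one word, and apply that permutation.

We choose a cutoff $N_0$ according to the size of $n$.

- If $n>w^4$, heapsort the first $\lceil n/\log n\rceil$ keys and compress them. This frees $\Omega(n/w)$ words. That is enough to store $O(\theta)$ counters and to run the given algorithm on $N_0=n/w^2$ keys. At the end we restore these keys and merge them with the rest.
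- If $n\le w^4$, put $N_0=\theta^2$. Counters then have $O(\log w)$ bits, so $O(\theta)$ of them fit in one word.

In both cases we can sort subarrays of at most $N_0$ keys in time $O(\tau)$ per key. We sort a subarray of $N>N_0$ keys recursively:

1. Cut it into groups of $\theta^2$ keys and sort each group. Move every $\theta$-th key of each group to the front. Recursively sort this sample, whose size is $Z\le N/\theta$.
2. Take every $\lceil Z/\theta\rceil$-th sample key as a splitter, and build a fusion node on the splitters.
3. Classify the other keys into $O(\theta)$ classes: those equal to a given splitter, and those in a given open interval determined by the splitters. Count the classes, and permute the keys into class order by the cycle-leader method of [7].
4. Recursively sort each open class, and merge the result with the sample.

An open interval contains at most $Z/\theta$ sample keys. A group with $j$ sample keys in the interval has at most $\theta(j+1)$ keys in it. Each open class therefore has at most
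$$\theta\bigl(Z/\theta+\lceil N/\theta^2\rceil\bigr)\le3N/\theta$$
keys.

Since $n/N_0\le w^4$ and $\theta=w^{\Omega(1)}$, the recursion has constant depth. Its calls at any one level use disjoint subarrays. Apart from the base cases, each level takes $O(n)$ time. Each active call needs $O(1)$ words besides its counters. The total is $O(\tau n)$ time and $O(1)$ extra words. ∎
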